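\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title{Bounded groups and Hilbert's fifth problem in infinite dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\epsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\ku}{\mathcal}
\newcommand{\HS}{{\rm HS}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\begin{document}

\begin{abstract}
We give a negative solution to Enflo's version of Hilbert's fifth problem, which concerns topological groups that are uniformly homeomorphic to Banach spaces. Hilbert space carries a uniformly continuous group law that is non-commutative, has small subgroups and has no non-trivial one-parameter subgroup. Also, for $1\leqslant p<\infty$, the group of integer valued functions in $L^p$ is uniformly homeomorphic to $L^p$. The examples can be described in terms of the large scale geometry of metrisable groups. They differ from $L^p$ by groups with property (OB), and we show that the resulting quasi-isometries lie at bounded distance from uniform homeomorphisms.
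\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the work of A. Gleason \cite{gleason} and of D. Montgomery and L. Zippin \cite{MZ}, a topological group that is locally homeomorphic to $\R^n$ is a Lie group. A central step is to show that such a group has no small subgroups. The literal analogue for groups modelled on Banach spaces fails badly. For example, if $K$ is a non-trivial finite group, the group $L^0(K)$ of measurable $K$-valued functions on $[0,1]$, which goes back to S. Hartman and J. Mycielski \cite{HM}, has small subgroups, and yet C. Bessaga and A. Pe\l czy\'nski \cite{BP} showed it to be homeomorphic to $\ell^2$. See \cite{DT} for a general result of this kind.

In finite dimensions, however, continuous maps are uniformly continuous on compact sets. P. Enflo \cite{enflo1,enflo2} therefore proposed to study the problem in the uniform category. The model case is that of a {\em uniform Banach group}, i.e., a Banach space equipped with a group law whose operations are uniformly continuous for the norm. Enflo obtained positive results under extra hypotheses, such as differentiability in one variable, or commutativity together with quantitative conditions on the group and the model space. An account of the theory is given in Chapter 17 of \cite{BL}; see also \cite{PW}, and \cite{minimal} for related positive results.

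One obtains uniform Banach groups by transporting addition along a uniform homeomorphism between Banach spaces. By the examples of I. Aharoni and J. Lindenstrauss \cite{AL} and M. Ribe \cite{ribe}, the resulting group need not be isomorphic to the space that carries it, but it is of course still a Banach space. To our knowledge, no other examples have been found, and the basic questions have remained open.

\begin{prob}\label{enflo}
Is every uniform Banach group commutative? Is it free of small subgroups? If it is commutative, is it isomorphic to the additive group of a Banach space?
\end{prob}

We answer all three questions in the negative, already for Hilbert space.

Our examples can be described in the framework of C. Rosendal \cite{rosendal}. There, compactness is replaced by {\em property (OB)}, that is, boundedness in every compatible left-invariant metric, and this provides many metrisable groups with an intrinsic quasi-isometry type. Groups with property (OB) are then as negligible at large scale as compact groups are in the classical theory. As we shall see, a uniform Banach group always has the quasi-isometry type of its underlying space. Our counterexamples are groups that differ from a Banach space by a group with property (OB). Two such groups are visible in the exact sequences
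$$
0\to L^p(\Z)\to L^p\overset{q}{\to} L^0(\T)\to 0,
\qquad
1\to L^0(K)\to L^p\times L^0(K)\to L^p\to 0,
$$
where $L^p(\Z)$ is the group of integer valued functions in $L^p$, $\T=\R/\Z$ and $K$ is a compact group. In finite dimensions, the corresponding compact discrepancies are detected by the topology. Our main results state that here not even the uniform structure detects them. Two maps into a Banach space are {\em close} if their difference is bounded.

\begin{thm}\label{thm integer}
For $1\leqslant p<\infty$, the inclusion $L^p(\Z)\to L^p$ is close to a uniform homeomorphism of $L^p(\Z)$ onto $L^p$.
\end{thm}

\begin{thm}\label{thm product}
Let $1\leqslant p<\infty$ and let $K$ be a metrisable profinite group or the circle. Then the projection $L^p\times L^0(K)\to L^p$ is close to a uniform homeomorphism of $L^p\times L^0(K)$ onto $L^p$.
\end{thm}

These provide the solution to Problem \ref{enflo}, by group laws arbitrarily near to ordinary addition.

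\begin{cor}\label{cor main}
Let $\eps>0$ and let $X=L^p$, $1\leqslant p<\infty$, e.g., let $X$ be separable infinite-dimensional Hilbert space. There are uniform Banach group structures $*_1$ and $*_2$ on $X$, with identity $0$ and
$$
\norm{x*_iy-(x+y)}\leqslant \eps\qquad\text{for all }x,y\in X,
$$
so that
\begin{enumerate}
\item $(X,*_1)$ is commutative and has no non-trivial one-parameter subgroup,
\item every identity neighbourhood in $(X,*_2)$ contains a non-commutative finite subgroup, and $(X,*_2)$ has no non-trivial one-parameter subgroup.
\end{enumerate}
In particular, neither group is locally isomorphic to a Banach--Lie group.
\end{cor}

Since these are global examples, they also settle the local form of the problem, where the group is only assumed to be uniformly modelled on a Banach space near the identity.

Everything is derived from the fact that the first of the two exact sequences splits in the uniform category.

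\begin{thm}\label{thm section}
For $1\leqslant p<\infty$, there is a bounded uniformly continuous map $s\colon L^0(\T)\to L^p$ so that $q\circ s={\rm id}$.
\end{thm}

Using non-linear sections of quotient maps to produce uniform homeomorphisms is a familiar method in Banach space theory \cite{AL,kalton}. To construct our section, we start from the equally familiar observation that rounding a real number becomes continuous on average if it is preceded by an independent random shift. The difficulty is that the shift must be defined on the same probability space as the function being rounded, and no single random variable is independent of all others. So the shift has to move with the function, and must do so uniformly continuously. We take it to be Gaussian, and reduce the problem to choosing a unit vector almost orthogonal to a moving subspace of bounded dimension. This is done by induction on the dimension, using a theorem of P. K. Lin and Y. Sternfeld \cite{LS} that grew out of the Lipschitz contractibility of infinite-dimensional spheres \cite{BS}. Their theorem is the only substantial external result that the proofs require.

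\section{Basic theory}

\subsection{Groups of measurable functions}
Fix a standard atomless probability space $(\Omega,\PP)$ and let $L^p=L^p(\Omega,\R)$. For a compact metrisable group $K$ with a compatible two-sided invariant metric $d_K\leqslant 1$, let $L^0(K)$ be the group of measurable maps $\Omega\to K$, modulo null sets, with the complete two-sided invariant metric
$$
d(f,g)=\E\, d_K(f,g).
$$
For $t\in\T$, we let $|t|$ be the distance from $t$ to $0$. Reduction modulo $1$ is a $1$-Lipschitz homomorphism $q\colon L^p\to L^0(\T)$ with kernel $L^p(\Z)$.

We write $X\approx Y$ when $X$ and $Y$ are uniformly homeomorphic. Countable products are given the product uniformity.

\begin{lemma}\label{profinite}
For every compact metrisable group $K$, we have $L^0(K)\approx L^0(K)^\N$. If $K$ is non-trivial and profinite, then $L^0(K)\approx L^0(\Z/2)$.
\end{lemma}

\begin{proof}
Partition $\Omega$ into sets $\Omega_n$ of positive measure and identify each of these, after normalisation, with $\Omega$. This identifies $L^0(K)$ with $L^0(K)^\N$, equipped with the metric $\sum_n\PP(\Omega_n)d(f_n,g_n)$, which induces the product uniformity.

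Next, $L^0(\prod_nK_n)\approx\prod_nL^0(K_n)$ in the obvious way. Also, by Markov's inequality, a homeomorphism between compact groups $K$ and $K'$ induces a uniform homeomorphism between $L^0(K)$ and $L^0(K')$. If $K$ is non-trivial and profinite, then $K^\N$ and $(\Z/2)^\N$ are both Cantor sets, so
$$
L^0(K)\approx L^0(K^\N)\approx L^0\big((\Z/2)^\N\big)\approx L^0(\Z/2).\qedhere
$$
\end{proof}

\subsection{The large scale geometry of uniform Banach groups}
We recall the following from \cite{rosendal}.

\begin{defi}
A subset of a metrisable group $G$ has {\em property (OB) relative to $G$} if it is bounded in each compatible left-invariant metric on $G$. When this holds for $G$ itself, $G$ has {\em property (OB)}.
\end{defi}

It is shown in \cite{rosendal} that, if $G$ is separable and is generated by a symmetric open set $V$ with property (OB) relative to $G$, then the word metric $\rho_V$ is independent of $V$ up to quasi-isometry. This defines the {\em quasi-isometry type} of $G$. The next proposition is the argument of H. Corson and V. Klee \cite{CK} in this language.

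\begin{prop}\label{large scale}
Let $G$ be a separable metrisable group with its left uniformity and let $\phi\colon G\to X$ be a uniform homeomorphism onto a Banach space. Then $G$ has a quasi-isometry type and $\phi$ is a quasi-isometry.
\end{prop}

\begin{proof}
Pick a symmetric open $V\ni1$ so that $\norm{\phi(gv)-\phi(g)}\leqslant 1$ for all $g\in G$ and $v\in V$. For each open $W\ni 1$, there is $\delta_W>0$ so that $g\inv h\in W$ whenever $\norm{\phi(g)-\phi(h)}\leqslant\delta_W$. By subdividing line segments in $X$, we get
$$
\norm{\phi(g)-\phi(h)}\leqslant k\delta_W\;\Rightarrow\; g\inv h\in W^k.
$$
So $V$ is contained in a power of every such $W$ and hence has property (OB) relative to $G$. Taking $W=V$, we see that $V$ generates $G$ and that
$$
\norm{\phi(g)-\phi(h)}\leqslant \rho_V(g,h)\leqslant \delta_V\inv\norm{\phi(g)-\phi(h)}+1.\qedhere
$$
\end{proof}

\begin{exa}
Suppose that $G$ is a separable metrisable group and that the projection $L^p\times G\to L^p$ is close to a uniform homeomorphism. By Proposition \ref{large scale}, the subgroup $\{0\}\times G$ has property (OB) relative to the product, whence $G$ has property (OB). This necessary condition holds for $G=L^0(K)$. Indeed, cutting $\Omega$ into $n$ pieces of equal measure writes any $f\in L^0(K)$ as a product of $n$ elements at distance at most $1/n$ from the identity.
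\end{exa}

Note that the first of our exact sequences splits trivially at large scale, since taking representatives in $[0,1[$ gives a bounded section of $q$. That section is discontinuous. Our task is to repair it by a bounded perturbation.

\section{Uniformly continuous rounding}

\subsection{Avoiding a subspace of bounded dimension}
We use the following result.

\begin{thm}[P. K. Lin and Y. Sternfeld \cite{LS}]
If $C$ is a convex subset of a normed space and $C$ is not totally bounded, there is a Lipschitz map $\phi\colon C\to C$ with $\inf_{\xi\in C}\norm{\xi-\phi(\xi)}>0$.
\end{thm}

\begin{lemma}\label{no fixed point}
There are $0<c\leqslant 1$ and a Lipschitz map $y\colon\ell^2\to\ell^2$ so that, for all $\xi\in\ell^2$,
$$
\sum_n|y(\xi)_n|\leqslant 1\qquad\text{and}\qquad\norm{\xi-y(\xi)}\geqslant c.
$$
\end{lemma}

\begin{proof}
The set $C=\{\xi\in\ell^2\mid \sum_n|\xi_n|\leqslant 1\}$ is closed and convex and is not totally bounded. Let $\phi\colon C\to C$ be as in the theorem, let $P\colon \ell^2\to C$ be the nearest point projection and put $y=\phi\circ P$. As $P$ is $1$-Lipschitz and fixes $y(\xi)$, we have $\norm{\xi-y(\xi)}\geqslant\norm{P\xi-\phi(P\xi)}$.
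\end{proof}

Let $H$ be real $\ell^2$ and $S_H$ its unit sphere. Let $\ku P_d$ be the set of self-adjoint operators $A$ on $H$ with $0\leqslant A\leqslant 1$ and rank at most $d$. Sets of operators are always given the operator norm metric. We shall use that, for continuous $\psi\colon\R\to\R$, the map $A\mapsto\psi(A)$ is uniformly continuous on bounded sets of self-adjoint operators, as one sees by approximating $\psi$ by polynomials.

\begin{lemma}\label{selection}
For all $d\geqslant 0$ and $\eps>0$, there is a uniformly continuous map $v\colon\ku P_d\to S_H$ so that $\langle Av(A),v(A)\rangle\leqslant\eps$ for all $A\in\ku P_d$.
\end{lemma}

\begin{proof}
The proof is by induction on $d$, the case $d=0$ being trivial. So assume that the lemma holds for $d-1$ and every $\eps$. Let $c$ and $y$ be as in Lemma \ref{no fixed point} and set $\delta=c/10$. We first construct a bounded uniformly continuous map $u\colon \ku P_d\to H$ satisfying
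\begin{equation}\label{eq u}
\norm{(1-B)u(B)}\geqslant c\delta/2\qquad\text{for all }B\in\ku P_d.
\end{equation}

Fix $e\in S_H$ and write $e^\perp$ as an orthogonal sum of infinite-dimensional subspaces $H_1,H_2,\ldots$. For $B\in\ku P_d$, put $x=x(B)=e-Be$ and let
$$
\ku D=\{B\in\ku P_d\mid \norm{x(B)}\leqslant 1/2\}.
$$
For $B\in\ku D$, we have $\langle Be,e\rangle\geqslant 1/2$ and may define an operator $B'$ by
$$
B'w=Bw-\frac{\langle Be,w\rangle}{\langle Be,e\rangle}\,Be.
$$
By the Cauchy--Schwarz inequality, $0\leqslant B'\leqslant B$. Moreover, $B'$ vanishes on $\ker B$ and on $e\notin\ker B$, so $B'\in\ku P_{d-1}$. The map $B\mapsto B'$ is Lipschitz on $\ku D$.

Identify each $H_n$ isometrically with $H$ and apply one and the same map from the induction hypothesis, with $\eps=\delta^2$, to the compressions of $B'$ to the $H_n$. This gives unit vectors $v_n(B)\in H_n$ with $\langle B'v_n(B),v_n(B)\rangle\leqslant\delta^2$, so that the maps $v_n$ have a common modulus of uniform continuity on $\ku D$. Define a linear isometry $J=J(B)\colon\ell^2\to H$ by $J\xi=\sum_n\xi_nv_n(B)$. Since the $H_n$ are orthogonal,
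$$
\norm{J(B_1)-J(B_2)}=\sup_n\norm{v_n(B_1)-v_n(B_2)},
$$
and hence $J$ is uniformly continuous on $\ku D$. As $v_n\perp e$, we have $\langle Be,v_n\rangle=-\langle x,v_n\rangle$. So, provided that $\norm x\leqslant 3\delta$,
\begin{equation}\label{eq Bv}
\norm{Bv_n}^2\leqslant\langle Bv_n,v_n\rangle\leqslant\langle B'v_n,v_n\rangle+2\norm x^2\leqslant 19\delta^2.
\end{equation}

Let $\chi\colon[0,\infty[\,\to[0,1]$ be a Lipschitz function equal to $1$ on $[0,2\delta]$ and to $0$ on $[3\delta,\infty[$. Set
$$
u(B)=e-\delta\,\chi(\norm x)\,Jy(J^*x/\delta)
$$
for $B\in\ku D$, and $u(B)=e$ otherwise. Then $u$ is bounded and is uniformly continuous on $\ku D$. Also, $u(B)=e$ whenever $\norm x\geqslant 3\delta$. Since $3\delta\leqslant 3/10$ and $x(B)$ is $1$-Lipschitz in $B$, it follows that $u$ is uniformly continuous on all of $\ku P_d$.

If $\norm x\geqslant 3\delta$, then $(1-B)u(B)=x$ and (\ref{eq u}) is clear. Otherwise, abbreviating $\chi=\chi(\norm x)$ and $y=y(J^*x/\delta)$, we have
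$$
(1-B)u(B)=\big(x-\delta\chi Jy\big)+\delta\chi BJy.
$$
By (\ref{eq Bv}) and since $\sum_n|y_n|\leqslant 1$, the last term has norm at most $5\delta^2=c\delta/2$. If $\norm x\leqslant 2\delta$, then $\chi=1$ and
$$
\norm{x-\delta Jy}\geqslant\norm{J^*x-\delta y}\geqslant c\delta.
$$
If $\norm x\geqslant 2\delta$, then $\norm{x-\delta\chi Jy}\geqslant\delta\geqslant c\delta$. This proves (\ref{eq u}).

Now let $\eps>0$ be given and put $\psi(t)=\min\{1,t/\eps\}$. For $A\in\ku P_d$, also $\psi(A)\in\ku P_d$, and we set
$$
w(A)=\big(1-\psi(A)\big)\,u\big(\psi(A)\big).
$$
Then $w$ is uniformly continuous and, by (\ref{eq u}), bounded away from $0$. As $1-\psi$ vanishes on $[\eps,\infty[$, the vector $w(A)$ lies in the sum of the eigenspaces of $A$ with eigenvalue less than $\eps$. So $v(A)=w(A)/\norm{w(A)}$ is as required.
\end{proof}

\begin{cor}\label{HS}
Let $\ku K$ be a real Hilbert space and $R\geqslant 1$. On the set of operators $T\colon H\to\ku K$ with Hilbert--Schmidt norm $\norm T_\HS\leqslant R$, there is a uniformly continuous map $T\mapsto v(T)\in S_H$ so that $\norm{Tv(T)}\leqslant 1$.
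\end{cor}

\begin{proof}
The operator $T^*T$ has trace at most $R^2$ and so has at most $d=\lfloor 2R^2\rfloor$ eigenvalues above $1/2$. Hence $A=R^{-2}(T^*T-\frac12)_+$ belongs to $\ku P_d$. It depends uniformly continuously on $T$, and $T^*T\leqslant\frac12+R^2A$. Now apply Lemma \ref{selection} with $\eps=1/(2R^2)$.
\end{proof}

\subsection{Gaussian shifts}
From now on, we take $\Omega=\R^\N$ with the product of standard Gaussian measures. For $x\in H$, let $Z_x(\omega)=\sum_nx_n\omega_n$. The map $x\mapsto Z_x$ is linear and
$$
\E\, e^{iZ_x}=e^{-\norm x^2/2},\qquad \norm{Z_x}_p=c_p\norm x,
$$
where $c_p$ depends only on $p$ and $c_1\leqslant 1$.

The next lemma says that the directions $v$ in which a given function fails to be nearly independent of $Z_v$ are controlled by a Hilbert--Schmidt operator. It rests on the classical Fock space description of $L^2(\Omega)$, for which see \cite{janson}.

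\begin{lemma}\label{fock}
There are a real Hilbert space $\ku F$ and a real-linear map assigning to each $F\in L^2(\Omega,\C)$ an operator $T_F\colon H\to\ku F$ so that $\norm{T_F}_\HS\leqslant\norm F_2$ and
$$
\big|\E\big(Fe^{-i\lambda Z_v}\big)\big|\leqslant e^{-\lambda^2/2}\norm F_2+\norm{T_Fv}
$$
for all $v\in S_H$ and $\lambda\in\R$.
\end{lemma}

\begin{proof}
Let $H_\C$ be the complexification of $H$ and put $\ku F=\bigoplus_{m\geqslant0}H_\C^{\otimes m}$. For $x\in H$, set
$$
\kappa(x)=e^{-\norm x^2/2}\bigoplus_{m\geqslant 0}\frac{x^{\otimes m}}{\sqrt{m!}}\in\ku F.
$$
Then $\langle\kappa(x),\kappa(x')\rangle=e^{-\norm{x-x'}^2/2}=\langle e^{iZ_x},e^{iZ_{x'}}\rangle$. So $e^{iZ_x}\mapsto\kappa(x)$ extends to a linear isometry on the closed span of the functions $e^{iZ_x}$. Composing it with the orthogonal projection onto this span, we get a linear contraction $W\colon L^2(\Omega,\C)\to\ku F$ with
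$$
\E\big(Fe^{-iZ_x}\big)=\langle WF,\kappa(x)\rangle.
$$

Write $\ku F=\C\oplus(H_\C\otimes\ku F)$ and accordingly $WF=(a_F,\tau_F)$. Define $T_F$ by $\langle T_Fv,\zeta\rangle=\langle\tau_F,v\otimes\zeta\rangle$ for $v\in H$ and $\zeta\in\ku F$. Regarding $\ku F$ as a real Hilbert space, we have $\norm{T_F}_\HS=\norm{\tau_F}\leqslant\norm F_2$. Finally, for $v\in S_H$, the unit vector $\kappa(\lambda v)$ has the form $(e^{-\lambda^2/2},v\otimes\zeta)$, where necessarily $\norm\zeta\leqslant1$. Therefore,
$$
|\langle WF,\kappa(\lambda v)\rangle|\leqslant e^{-\lambda^2/2}|a_F|+\norm{T_Fv}.\qedhere
$$
\end{proof}

\begin{lemma}\label{one scale}
For all $\lambda,\eta>0$, there are $\delta>0$ and a uniformly continuous map $v\colon L^0(\T)\to S_H$ so that, for all $g\in L^0(\T)$,
$$
\PP\big(|g-q(\lambda Z_{v(g)})|\leqslant\delta\big)\leqslant\eta.
$$
\end{lemma}

\begin{proof}
Let $N\geqslant 1$ be an integer, to be chosen below. For $g\in L^0(\T)$, put $F_k=e^{2\pi ikg}$ and
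$$
T(g)=\bigoplus_{|k|<N}T_{F_k}\colon H\to\ku F^{2N-1}.
$$
Then $\norm{T(g)}_\HS\leqslant\sqrt{2N}$. Each $F_k\in L^2(\Omega,\C)$ depends uniformly continuously on $g$, and hence so does $T(g)$. By Corollary \ref{HS}, there is a uniformly continuous map $v\colon L^0(\T)\to S_H$ with $\norm{T(g)v(g)}\leqslant 1$. In particular,
$$
\sum_{|k|<N}\norm{T_{F_k}v(g)}\leqslant\sqrt{2N}.
$$

Consider the normalised Fej\'er kernel
$$
\varphi(t)=\Big(\frac{\sin\pi Nt}{N\sin\pi t}\Big)^2=\sum_{|k|<N}\frac{N-|k|}{N^2}\,e^{2\pi ikt}.
$$
It is non-negative, and $\varphi(t)\geqslant 4/\pi^2>1/4$ when $|t|\leqslant\delta:=1/(2N)$. Writing $v=v(g)$ and using Lemma \ref{fock}, we find that
\[\begin{split}
\PP\big(|g-q(\lambda Z_v)|\leqslant\delta\big)
&\leqslant 4\,\E\,\varphi\big(g-q(\lambda Z_v)\big)\\
&\leqslant\frac4N\sum_{|k|<N}\big|\E\big(F_ke^{-2\pi ik\lambda Z_v}\big)\big|\\
&\leqslant\frac4N\Big(\sum_{k\in\Z}e^{-2\pi^2k^2\lambda^2}+\sqrt{2N}\Big).
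\end{split}\]
This bound does not depend on $g$ and is at most $\eta$ once $N$ is large enough.
\end{proof}

\subsection{The section}
Fix $1\leqslant p<\infty$. By adding up Gaussian shifts of rapidly decreasing size, we obtain a single shift that works at all scales.

\begin{prop}\label{all scales}
There is a bounded uniformly continuous map $U\colon L^0(\T)\to L^p$ so that
$$
\lim_{\delta\to0_+}\;\sup_{f\in L^0(\T)}\PP\big(|f-qU(f)|\leqslant\delta\big)=0.
$$
\end{prop}

\begin{proof}
Set $\lambda_1=1$. Given $\lambda_k$, let $\delta_k$ and $v_k$ be provided by Lemma \ref{one scale} for $\lambda=\lambda_k$ and $\eta=2^{-k}$, and put $\lambda_{k+1}=\min\{\lambda_k/2,\,2^{-k-2}\delta_k\}$. Define $U_0=0$ and
$$
U_k(f)=U_{k-1}(f)+\lambda_kZ_{v_k(f-qU_{k-1}(f))}.
$$
By induction, each $U_k\colon L^0(\T)\to L^p$ is uniformly continuous. Since $\norm{U_k(f)-U_{k-1}(f)}_p=c_p\lambda_k$, the $U_k$ converge uniformly to a bounded uniformly continuous map $U$.

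By the choice of $v_k$, we have $\PP(|f-qU_k(f)|\leqslant\delta_k)\leqslant2^{-k}$. Also, $\E|U(f)-U_k(f)|\leqslant2\lambda_{k+1}$, so Markov's inequality gives
$$
\PP\big(|U(f)-U_k(f)|\geqslant\delta_k/2\big)\leqslant4\lambda_{k+1}/\delta_k\leqslant2^{-k}.
$$
Thus $\PP(|f-qU(f)|\leqslant\delta_k/2)\leqslant2^{1-k}$ for all $f$ and $k$.
\end{proof}

Observe that no such $U$ can have relatively compact range. For otherwise Schauder's theorem would give $x=U(qx)$ for some $x\in L^p$, and then $f=qx$ would satisfy $f-qU(f)=0$. This explains the role of the Lin--Sternfeld theorem.

\begin{proof}[Proof of Theorem \ref{thm section}]
For $t\in\T$, let $\{t\}$ be its representative in $[0,1[$. Define
$$
s(f)=U(f)+\{f-qU(f)\}.
$$
Clearly, $s$ is bounded and $qs(f)=f$. It remains to see that the second summand is uniformly continuous in $f$.

If $t,t'\in\T$ and $|t-t'|<|t|$, then a shortest arc from $t$ to $t'$ misses $0$, whence $|\{t\}-\{t'\}|=|t-t'|$. In any case, $|\{t\}-\{t'\}|\leqslant 1$. So, if $g=f-qU(f)$ and $g'=f'-qU(f')$, then, for every $\delta>0$,
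\[\begin{split}
\norm{\{g\}-\{g'\}}_p^p
&\leqslant\E|g-g'|+\PP\big(|g-g'|\geqslant\delta\big)+\PP\big(|g|\leqslant\delta\big)\\
&\leqslant(1+\delta\inv)\,d(g,g')+\PP\big(|g|\leqslant\delta\big).
\end{split}\]
By Proposition \ref{all scales}, we can choose $\delta$ so that the last term is small for all $f$ simultaneously. As $g$ depends uniformly continuously on $f$, the result follows.
\end{proof}

\section{Group structures on $L^p$}

Fix $s$ as in Theorem \ref{thm section} and let $M=\sup_f\norm{s(f)}_p$. Then
\begin{equation}\label{eq split}
L^p(\Z)\times L^0(\T)\to L^p,\qquad(n,f)\mapsto n+s(f),
\end{equation}
is a uniform homeomorphism, with inverse $x\mapsto(x-s(qx),qx)$. This already exhibits a uniform Banach group with small subgroups.

\subsection{The bounded factor}
To pass from the circle to other compact groups, we use $s$ to expand a circle valued function into digits.

\begin{prop}\label{circle}
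$L^0(\T)\approx L^0(\Z/2)$.
\end{prop}

\begin{proof}
Write $A=L^0(\T)$. For $m\geqslant2$, let $C_m$ be the subgroup of $\T$ of order $m$ and define
$$
\Phi_m\colon L^0(C_m)\times A\to A,\qquad\Phi_m(b,f)=b+q\big(s(f)/m\big).
$$
Since $m\Phi_m(b,f)=f$, this is a uniform homeomorphism with inverse
$$
g\mapsto\big(g-q(s(mg)/m),\,mg\big).
$$
Moreover, each set $\Phi_m(\{b\}\times A)$ has diameter at most $2M/m$.

We inductively choose integers $m_k\geqslant 2$ and uniform homeomorphisms
$$
\Psi_k\colon L^0(C_{m_1})\times\ldots\times L^0(C_{m_k})\times A\to A
$$
by letting $\Psi_0={\rm id}$ and
$$
\Psi_k(b_1,\ldots,b_k,f)=\Psi_{k-1}\big(b_1,\ldots,b_{k-1},\Phi_{m_k}(b_k,f)\big).
$$
As $\Psi_{k-1}$ is uniformly continuous, we can take $m_k$ so large that all the sets
$$
A(b_1,\ldots,b_k)=\Psi_k\big(\{(b_1,\ldots,b_k)\}\times A\big)
$$
have diameter at most $2^{-k}$. For each $k$, these are non-empty closed sets partitioning $A$, and $A(b_1,\ldots,b_k)\subseteq A(b_1,\ldots,b_{k-1})$. Since $A$ is complete, we thus get a bijection
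$$
\Psi\colon\prod_kL^0(C_{m_k})\to A,\qquad\{\Psi(b)\}=\bigcap_kA(b_1,\ldots,b_k).
$$
It is the uniform limit of the uniformly continuous maps $b\mapsto\Psi_k(b_1,\ldots,b_k,0)$, and so is uniformly continuous. The $k$th coordinate of $\Psi\inv$ is also the $k$th coordinate of $\Psi_k\inv$, so $\Psi\inv$ is uniformly continuous too. Therefore, $A\approx L^0(\prod_kC_{m_k})$ and Lemma \ref{profinite} applies.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm integer}]
Identify $L^0(\Z/2)$ with the set of $\{0,1\}$-valued functions in $L^p$ and let $\beta\colon L^0(\T)\to L^0(\Z/2)$ be a uniform homeomorphism. The bijection
$$
L^p(\Z)\times L^0(\Z/2)\to L^p(\Z),\qquad(n,b)\mapsto2n+b,
$$
is a uniform homeomorphism, because $\lfloor z/2\rfloor$ and $z-2\lfloor z/2\rfloor$ are $1$-Lipschitz functions of $z\in\Z$. Compose $x\mapsto x/2$, the inverse of (\ref{eq split}), ${\rm id}\times\beta$ and this bijection. The result is the uniform homeomorphism $h\colon L^p\to L^p(\Z)$ given by
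$$
h(x)=x-2s\big(q(x/2)\big)+\beta\big(q(x/2)\big).
$$
Since $\norm{h(x)-x}_p\leqslant2M+1$ for all $x$, the map $h\inv$ is close to the inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm product}]
We may assume that $K$ is non-trivial. By Lemma \ref{profinite} and Proposition \ref{circle}, the spaces $L^0(\T)$, $L^0(K)$ and $L^0(\Z/2)\times L^0(\Z/2)$ are all uniformly homeomorphic to $L^0(\Z/2)$. So there is a uniform homeomorphism $\theta\colon L^0(\T)\times L^0(K)\to L^0(\T)$. Transporting ${\rm id}\times\theta$ by (\ref{eq split}), we obtain the uniform homeomorphism
$$
L^p\times L^0(K)\to L^p,\qquad(x,a)\mapsto x-s(qx)+s\big(\theta(qx,a)\big),
$$
which is within distance $2M$ of the projection.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor main}]
Let $G_1=L^p(\Z)$ and $G_2=L^p(\Z)\times L^0(S_3)$, where $S_3$ is the symmetric group on three letters. Let $\pi_i\colon G_i\to L^p$ be the natural homomorphisms. By Theorems \ref{thm integer} and \ref{thm product}, each $\pi_i$ is close to a uniform homeomorphism $\Theta_i\colon G_i\to L^p$. After translating $\Theta_i$, we may assume that it maps the identity to $0$. After multiplying both $\pi_i$ and $\Theta_i$ by a small positive scalar, we may also assume that $\norm{\Theta_i(g)-\pi_i(g)}\leqslant\eps/3$ for all $g$. Set
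$$
x*_iy=\Theta_i\big(\Theta_i\inv(x)\cdot\Theta_i\inv(y)\big).
$$
Since $G_i$ has a compatible two-sided invariant metric, its multiplication and inversion are uniformly continuous. So $*_i$ is a uniform Banach group structure and, as $\pi_i$ is a homomorphism, $\norm{x*_iy-(x+y)}\leqslant\eps$.

No non-zero element of $L^p(\Z)$ is divisible by every integer, and $L^0(S_3)$ has exponent $6$. Hence every homomorphism $\R\to G_i$ is trivial. Moreover, if $E\subseteq\Omega$ has positive measure, the $S_3$-valued functions that are constant on $E$ and trivial off $E$ form a copy of $S_3$ of diameter at most $\PP(E)$. This proves (1) and (2). Finally, a local isomorphism with a Banach--Lie group would give a non-trivial local one-parameter subgroup, and this would extend to a homomorphism $\R\to G_i$.
\end{proof}

\begin{exa}
By (\ref{eq split}), the formula
$$
t\cdot x=x-s(qx)+s(qx+t),\qquad t\in\T,\; x\in L^2,
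$$
defines a uniformly continuous action of the circle on Hilbert space with $|t|\leqslant\norm{t\cdot x-x}\leqslant2M$. In particular, Hilbert space has a uniformly continuous involution whose displacement is bounded and also bounded away from $0$.
\end{exa}

\begin{exa}
Quantitative assumptions on the moduli of continuity change the picture. Suppose that $\alpha>1/p$ and that $h\colon L^p\to L^p(\Z)$ satisfies $\norm{h(x)-h(y)}_p\leqslant C\norm{x-y}_p^\alpha$ for small distances. For integer valued functions, $\norm n_1\leqslant\norm n_p^p$. So, as a map into $L^1$, $h$ is H\"older of exponent $\alpha p>1$ and is therefore constant. Thus, for $p>1$, the homeomorphism of Theorem \ref{thm integer} cannot be made Lipschitz.
\end{exa}

\section{Open problems}

\begin{prob}
For which Polish groups $G$ with a compatible two-sided invariant metric and property (OB) is $\ell^2\times G$ uniformly homeomorphic to $\ell^2$? Does this hold for $L^0({\rm SU}(2))$, or for the unitary group of the hyperfinite ${\rm II}_1$ factor?
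\end{prob}

\begin{prob}
Does every infinite-dimensional Banach space carry a non-commutative uniform Banach group structure? By Corollary \ref{cor main}, this holds whenever the space has a complemented copy of some $L^p$, $1\leqslant p<\infty$. What about $c_0$ and $\ell^1$?
\end{prob}

\begin{prob}
Is $L^1(\Z)$ bi-Lipschitz equivalent to $L^1$?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AL} I. Aharoni and J. Lindenstrauss, {\em Uniform equivalence between Banach spaces}, Bull. Amer. Math. Soc. 84 (1978), 281--283.

\bibitem{BL} Y. Benyamini and J. Lindenstrauss, {\em Geometric nonlinear functional analysis, Vol. 1}, Amer. Math. Soc. Colloq. Publ. 48, 2000.

\bibitem{BS} Y. Benyamini and Y. Sternfeld, {\em Spheres in infinite-dimensional normed spaces are Lipschitz contractible}, Proc. Amer. Math. Soc. 88 (1983), 439--445.

\bibitem{BP} C. Bessaga and A. Pe\l czy\'nski, {\em On spaces of measurable functions}, Studia Math. 44 (1972), 597--615.

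\bibitem{CK} H. Corson and V. Klee, {\em Topological classification of convex sets}, Proc. Sympos. Pure Math. 7 (1963), 37--51.

\bibitem{DT} T. Dobrowolski and H. Toru\'nczyk, {\em Separable complete ANR's admitting a group structure are Hilbert manifolds}, Topology Appl. 12 (1981), 229--235.

\bibitem{enflo1} P. Enflo, {\em Topological groups in which multiplication on one side is differentiable or linear}, Math. Scand. 24 (1969), 195--207.

\bibitem{enflo2} P. Enflo, {\em Uniform structures and square roots in topological groups, I and II}, Israel J. Math. 8 (1970), 230--252 and 253--272.

\bibitem{gleason} A. M. Gleason, {\em Groups without small subgroups}, Ann. of Math. 56 (1952), 193--212.

\bibitem{HM} S. Hartman and J. Mycielski, {\em On the imbedding of topological groups into connected topological groups}, Colloq. Math. 5 (1958), 167--169.

\bibitem{janson} S. Janson, {\em Gaussian Hilbert spaces}, Cambridge Tracts in Math. 129, Cambridge Univ. Press, 1997.

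\bibitem{kalton} N. J. Kalton, {\em Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. 55 (2004), 171--217.

\bibitem{LS} P. K. Lin and Y. Sternfeld, {\em Convex sets with the Lipschitz fixed point property are compact}, Proc. Amer. Math. Soc. 93 (1985), 633--639.

\bibitem{MZ} D. Montgomery and L. Zippin, {\em Small subgroups of finite-dimensional groups}, Ann. of Math. 56 (1952), 213--241.

\bibitem{PW} S. Prassidis and A. Weston, {\em Uniform Banach groups and structures}, C. R. Math. Acad. Sci. Soc. R. Can. 26 (2004), 25--32.

\bibitem{ribe} M. Ribe, {\em Existence of separable uniformly homeomorphic nonisomorphic Banach spaces}, Israel J. Math. 48 (1984), 139--147.

\bibitem{rosendal} C. Rosendal, {\em Large scale geometry of metrisable groups}, arXiv:1403.3106.

\bibitem{minimal} C. Rosendal, {\em Lipschitz structure and minimal metrics on topological groups}, Ark. Mat. 56 (2018), 185--206.

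\end{thebibliography}

\end{document}
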